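\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator{\Diff}{Diff}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\id}{\mathrm{id}}

\title{Symplectic Forms on the Four-Torus and Real Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the symplectic forms on $T^4$ cohomologous to any given constant form fall into infinitely many isotopy classes. This disproves the uniqueness conjecture for hyperk\"ahler surfaces. The exotic diffeomorphism of the $4$-ball detected by real Seiberg-Witten theory yields a non-standard form that is standard outside an arbitrarily small ball. It also yields two real forms that are isotopic, but not through real forms. The main step is to show that every homologically trivial symplectomorphism of a rational symplectic $4$-torus lifts to a finite cover on which it is symplectically isotopic to the identity.
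\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

J\"urgen Moser proved that a path of cohomologous symplectic forms on a closed manifold is induced by an isotopy \cite{Mos65}. Two forms joined by such a path are called \emph{isotopic}. The isotopy classes are the path components of
\[
\mathcal S(X,\omega)=\{\text{symplectic forms on $X$ cohomologous to $\omega$}\}.
\]
For a surface this space is convex. When $X$ is the $4$-torus or the $K3$ surface, the \emph{uniqueness conjecture for hyperk\"ahler surfaces} predicts that it is connected. The conjecture is recorded in Salamon's survey \cite{Sal13}; see also \cite[Chapters~13--14]{MS17}.

We show that the conjecture fails on the $4$-torus. In this introduction $(X,\omega)$ is either $T^4=\R^4/\Z^4$ with an arbitrary symplectic form with constant coefficients, or $T^2\times\Sigma$ with a product form, where $\Sigma$ is a closed surface of genus at least two.

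\begin{thm}\label{thm:infinite}
The space $\mathcal S(X,\omega)$ has infinitely many path components.
\end{thm}

This follows from a statement about all homotopy groups. Write $X=\R/\Z\times N$, where $N$ is $T^3$ or $S^1\times\Sigma$. Let $\mathcal D(N)$ be the group of compactly supported diffeomorphisms of $(0,1)\times N$ that are homotopic to the identity, as maps, by a compactly supported homotopy. We extend them to $X$ by the identity.

\begin{thm}\label{thm:injective}
For every $k\ge0$, the map $F\mapsto F^*\omega$ induces an injection
\[
\pi_k\,\mathcal D(N)\longrightarrow\pi_k\,\mathcal S(X,\omega).
\]
\end{thm}

Theorem~\ref{thm:infinite} is obtained by applying this to the diffeomorphisms of $S^1\times B^3$ found by Budney and Gabai \cite{BG19}. Real gauge theory provides examples of a different kind. Given an involution $\iota$, we call a symplectic form \emph{real} if $\iota$ reverses its sign.

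\begin{thm}\label{thm:real}\hfill
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item For every embedded ball $B\subset X$ there is a form in $\mathcal S(X,\omega)$ that equals $\omega$ outside $B$ and is not isotopic to $\omega$. The two forms become isotopic on every connected double cover of $X$.
\item On $T^4$, let $\omega=ds\wedge d\theta+dx\wedge dy$ and $\iota(s,\theta,x,y)=(s,-\theta,x+\frac12,-y)$. There is a real symplectic form that is isotopic to $\omega$, but is not isotopic to $\omega$ through real forms.
\end{enumerate}
\end{thm}

By Moser's theorem, $F^*\omega$ is isotopic to $\omega$ exactly when $F$ is isotopic to a symplectomorphism. The difficulty is that little is known about the symplectomorphisms of $T^4$, which has no closed holomorphic curves for a generic almost complex structure. We get around this by passing to covers.

\begin{thm}\label{thm:virtual}
Let $(X,\omega)$ be as above, and if $X=T^4$ suppose that $\omega$ has rational coefficients. Let $\phi$ be a symplectomorphism of $X$ that is homotopic to the identity. For all sufficiently large $n$, a lift of $\phi$ to the cover $\R/n\Z\times N$ is symplectically isotopic to the identity.
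\end{thm}

Two lines of work lead to these results. The first is Donaldson's moment map picture \cite{Don99}. It gives a geometric flow on $\mathcal S(X,\omega)$, studied by Krom and Salamon \cite{KS19}, which was hoped to carry every form on a hyperk\"ahler surface to the standard one. By Theorem~\ref{thm:infinite}, no flow within the cohomology class can do this on $T^4$.

The second is Seiberg-Witten theory with real structures. It began with the invariants of Tian and Wang \cite{TW09} and Nakamura \cite{Nak13}. Its Floer theory was built by Li \cite{Li22}, who asked for applications on the contact and symplectic side, and by Konno, Miyazawa and Taniguchi \cite{KMT24}. Using Miyazawa's real degree of $2$-knots \cite{Miy23}, Kang, Park and Taniguchi \cite{KPT26} recently detected an exotic diffeomorphism of the $4$-ball. They deduced that the symplectic forms on the ball which are standard near the boundary form a disconnected space. Theorem~\ref{thm:real}(i) says that this persists after the ball is placed in a closed torus, where an isotopy has no boundary condition to respect. Gauge theory enters our arguments only through their theorem, and only in Theorem~\ref{thm:real}.

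Cohomologous, non-isotopic forms on a closed manifold were first found by McDuff \cite{McD87}, in dimension six. In dimension four, the closest earlier result known to us is that of Lin, Wu, Xie and Zhang \cite{LWXZ25}, who obtained infinitely many isotopy classes on irrational ruled surfaces. There the symplectomorphism group is controlled by holomorphic spheres. Hajduk and Tralle \cite{HT08} studied whether diffeomorphisms of higher dimensional tori supported in a disc can be isotopic to symplectomorphisms. Our proof combines the foliation method of Gromov \cite{Gro85} and McDuff \cite{McD90} with an unwrapping argument in the spirit of Kirby's torus trick \cite{Kir69}.

All the forms we construct are pull-backs of $\omega$, so we prove nothing about uniqueness up to diffeomorphism. We also do not decide whether they can be joined to $\omega$ by a path whose cohomology class varies, or whether the cover in Theorem~\ref{thm:virtual} is necessary. The method needs an infinite cyclic cover, and leaves the $K3$ surface open.

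\subsection{Sectional Guide}
Section~\ref{sec:periodic} contains two elementary lemmas on periodic diffeomorphisms of a cylinder, and Section~\ref{sec:setup} fixes the symplectic setting. In Section~\ref{sec:compact} we use a symplectomorphism of the infinite cyclic cover as a clutching map, and show that the resulting closed manifold is ruled. In Section~\ref{sec:cutoff} the ruling is used to interpolate between the symplectomorphism and the identity. Theorems~\ref{thm:virtual} and~\ref{thm:injective} are proved in Section~\ref{sec:covers}. Section~\ref{sec:real} treats real structures. The examples that give Theorems~\ref{thm:infinite} and~\ref{thm:real} are in Section~\ref{sec:examples}.

\section{Periodic Diffeomorphisms of Cylinders}\label{sec:periodic}

In this section $N$ is any closed manifold, $Z=\R\times N$, and $s:Z\to\R$ is the projection. We fix a flow $T^\tau$ on $Z$ with $s\circ T^\tau=s+\tau$, and put $T=T^1$.

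Throughout the paper, a \emph{family} is a smooth family parametrized by a closed manifold, and we often omit the parameter. Homotopies of families are smooth. For an open manifold $W$ we write $\Diff_c(W)$ for the group of compactly supported diffeomorphisms. Families and homotopies in $\Diff_c(W)$ are required to have support in a common compact set, and homotopy groups are computed with such families.

\subsection{Moving cut-offs}

\begin{defn}
Let $\Phi$ be a family of diffeomorphisms of $Z$ commuting with $T$. A \emph{moving cut-off} of $\Phi$ is a family of diffeomorphisms $\Psi^\tau$, depending smoothly on an additional parameter $\tau\in\R$, such that for some constant $C$
\[
\Psi^{\tau+1}=T\Psi^\tau T^{-1},\qquad
\Psi^\tau=\Phi\ \text{ on }\{s\le\tau-C\},\qquad
\Psi^\tau=\id\ \text{ on }\{s\ge\tau+C\}.
\]
\end{defn}

\begin{lem}\label{lem:windows}
If $\Phi$ has a moving cut-off, then for all sufficiently large $n$ it is homotopic to the constant family $\id$ through diffeomorphisms commuting with $T^n$. If $T$ and all the $\Psi^\tau$ preserve a $2$-form, then the homotopy preserves it too.
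\end{lem}

\begin{proof}
By periodicity and compactness, we may enlarge $C$ so that $\Phi^{\pm1}$ and $(\Psi^\tau)^{\pm1}$ change $s$ by at most $C$, and so that $(\Psi^\tau)^{-1}=\Phi^{-1}$ on $\{s\le\tau-C\}$. For $a\le b$ put
\[
U(a,b)=\Psi^b(\Psi^a)^{-1},\qquad V(a,b)=(\Psi^a)^{-1}\Psi^b.
\]
Both are supported in $\{a-2C\le s\le b+2C\}$. Let $n>16C$. If $G$ is supported in a slab of width less than $n$, write $\langle G\rangle=\prod_{j\in\Z}T^{jn}GT^{-jn}$; the factors have disjoint supports. For $t\in[0,1]$ define
\[
A_t=\big\langle U(0,\tfrac{tn}2)\big\rangle,\qquad
B_t=\big\langle V(\tfrac n2,\tfrac n2+\tfrac{tn}2)\big\rangle .
\]
These commute with $T^n$, and $A_0B_0=\id$. We claim that $A_1B_1=\Phi$. It suffices to check this at points $x$ with $n/4\le s(x)\le5n/4$. At such points $B_1=V(n/2,n)$.

Suppose $n/4\le s(x)\le3n/4$. Then $B_1x=(\Psi^{n/2})^{-1}\Phi x$. This point lies in $\{2C<s<n-2C\}$, where $A_1=U(0,n/2)=\Psi^{n/2}$. Hence $A_1B_1x=\Phi x$.

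Suppose $3n/4\le s(x)\le5n/4$. Then $B_1x=\Psi^nx$. This point lies in $\{n/2+2C<s<2n-2C\}$, where $A_1=U(n,3n/2)$. Hence $A_1B_1x=\Psi^{3n/2}x=\Phi x$.

The last assertion is clear from the formulas.
\end{proof}

\subsection{From periodic to compactly supported isotopies}
\hfill\break
For a family $F$ in $\Diff_c((0,1)\times N)$, let $\widehat F=\prod_{j\in\Z}T^jFT^{-j}$ be its periodic extension to $Z$.

\begin{lem}\label{lem:unwrap}
Suppose that, for two consecutive positive integers $n$, the family $\widehat F$ is homotopic to $\id$ through diffeomorphisms commuting with $T^n$. Then $F$ is homotopic to $\id$ in $\Diff_c((0,1)\times N)$.
\end{lem}

\begin{proof}
The homotopy classes of families in $\Diff_c(Z)$ with the given parameter space form a group under composition. Conjugation by $T$ acts trivially on this group, because $T$ is joined to the identity by the flow $T^\tau$.

Fix one of the two values of $n$. The homotopy from $\id$ to $\widehat F$ is generated by time-dependent vector fields $\xi_t$ that are invariant under $T^n$, and hence bounded. Choose a function $\beta:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Let $H^\tau$ be the time-one map of $\beta(s-\tau)\xi_t$. It equals $\widehat F$ where $s-\tau$ is sufficiently negative, and equals $\id$ where $s-\tau\ge1$. Moreover $H^n=T^nH^0T^{-n}$. The families $H^\tau(H^0)^{-1}$, for $0\le\tau\le n$, have support in a common compact set, so $[H^n(H^0)^{-1}]=1$.

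Put
\[
F_-=\prod_{j<0}T^jFT^{-j},\qquad F_n=\prod_{0\le j<n}T^jFT^{-j},\qquad G=H^0F_-^{-1}.
\]
Then $G$ has compact support, and $T^nF_-T^{-n}=F_nF_-$. Therefore
\[
H^n(H^0)^{-1}=(T^nGT^{-n})\,F_n\,G^{-1}.
\]
Taking classes gives $1=[G][F]^n[G]^{-1}$, that is, $[F]^n=1$. This holds for two consecutive $n$, so $[F]=1$.

Finally, conjugate the null-homotopy by a diffeomorphism $\R\to(0,1)$ that is the identity on the projection of the support of $F$. This moves it into $(0,1)\times N$ and does not change $F$.
\end{proof}

\section{Topological Setup}\label{sec:setup}

\subsection{The infinite cyclic cover}
\hfill\break
Let $\Sigma$ be a closed connected Riemann surface of genus $g\ge1$ with an area form $\sigma$. When $g=1$ we take $\Sigma=\R^2/\Z^2$ with its standard complex structure, and we take $\sigma$ to be constant. From now on
\[
N=S^1\times\Sigma,\qquad Z=\R\times S^1\times\Sigma,\qquad \omega=ds\wedge d\theta+\sigma,
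\]
where $\theta\in S^1=\R/\Z$. We give $N$ and $Z$ the product metrics. Let
\[
T^\tau(s,\theta,z)=
\begin{cases}
(s+\tau,\theta,z+\tau v)&\text{if }g=1,\\
(s+\tau,\theta,z)&\text{if }g\ge2,
\end{cases}
\]
where $v\in\R^2$ is a fixed vector. This flow preserves $\omega$ when $v=0$. For general $v$ each map $T^\tau$ is a translation, so it again preserves $\omega$. We call the closed symplectic manifold $X=Z/\langle T\rangle$ a \emph{model}.

Up to scale and Moser's theorem on the factor $T^2$, every product form on $T^2\times\Sigma$ is a model. The isotopy of $T^2$ involved does not affect the statements to be proved. For tori we have the following.

\begin{lem}\label{lem:rational}
Let $\omega'$ be a symplectic form on $\R/\Z\times T^3$ with constant rational coefficients. A positive multiple of $\omega'$ is isomorphic to a model, by a diffeomorphism that preserves the coordinate $s\in\R/\Z$.
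\end{lem}

\begin{proof}
The restriction of $\omega'$ to $T^3$ has a rational line as its kernel. Choose integral coordinates $(\theta,x,y)$ on $T^3$ so that $\partial_\theta$ spans this line. After changing signs of coordinates and rescaling the form,
\[
\omega'=ds\wedge d\theta+\sigma+ds\wedge\gamma,
\]
where $\sigma$ is a positive multiple of $dx\wedge dy$ and $\gamma$ is a constant combination of $dx$ and $dy$. Choose $v$ with $\sigma(v,\cdot)=\gamma$. The map $(s,\theta,z)\mapsto(s,\theta,z+sv)$ pulls $\omega$ back to $\omega'$, and it conjugates translation in $s$ to $T^\tau$.
\end{proof}

We call the surfaces $\R\times S^1\times\{z\}\subset Z$ the \emph{cylinders}. A $2$-form $\Omega$ is positive on the cylinders if and only if $\Omega\wedge\sigma>0$.

\subsection{Markings}

\begin{defn}
A \emph{marking} of a diffeomorphism of $X$, or of $Z$, is a lift to the universal cover that commutes with all deck transformations of that manifold. In a \emph{marked family} the markings vary continuously.
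\end{defn}

Since $X$ and $Z$ are aspherical, a diffeomorphism has a marking if and only if it is homotopic to the identity. Markings extend uniquely along homotopies of families. A marking of a diffeomorphism $\phi$ of $X$ descends to a marked diffeomorphism $\Phi$ of $Z$ that commutes with $T$. We call $\Phi$ the \emph{unwrapping} of $\phi$.

Theorem~\ref{thm:virtual} is the case of a single map in the following statement.

\begin{thm}\label{thm:families}
Let $\Phi$ be the unwrapping of a marked family of symplectomorphisms of a model. For all sufficiently large $n$, the family $\Phi$ is homotopic to $\id$ through symplectomorphisms of $Z$ commuting with $T^n$.
\end{thm}

\section{Compactification and Holomorphic Cylinders}\label{sec:compact}

Periodicity plays no role in this section or the next. We fix a marked family $\Phi_q$, $q\in Q$, of symplectomorphisms of $Z$, and assume only that
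\begin{equation}\label{eq:bounded}
|s\circ\Phi_q-s|\le C_0
\end{equation}
for a constant $C_0$.

\subsection{Ruled surfaces}
\hfill\break
We use two standard theorems. We write $K$ for the canonical class.

\begin{thm}[Liu \cite{Liu96}, Ohta-Ono \cite{OO96}]\label{thm:liu}
Let $(M,\omega_M)$ be a closed minimal symplectic $4$-manifold with $K^2<0$ or $K\cdot[\omega_M]<0$. Then $M$ is $\CP^2$, or is an $S^2$-bundle over a surface with symplectic fibres.
\end{thm}

\begin{thm}[McDuff \cite{McD90}; see also \cite{Wen18}]\label{thm:mcduff}
Let $(M,\omega_M)$ be an $S^2$-bundle with symplectic fibres over a closed surface of positive genus, and let $A$ be the class of a fibre. For every compatible almost complex structure $J$, each point of $M$ lies on exactly one $J$-holomorphic sphere in the class $A$. These spheres are embedded and Fredholm regular. They are the fibres of a smooth fibration of $M$, which depends smoothly on $J$.
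\end{thm}

No genericity is needed in Theorem~\ref{thm:mcduff}, since $A$ generates $\pi_2(M)$ and so there is no bubbling.

\subsection{The clutching construction}
\hfill\break
The coordinate $w=e^{2\pi(s+i\theta)}$ identifies $Z$ with $\C^*\times\Sigma\subset\CP^1\times\Sigma$. Let $J_0$ be the product complex structure, and put
\[
U_-=\C\times\Sigma,\qquad U_+=(\CP^1\setminus\{0\})\times\Sigma,\qquad
S_-=\{0\}\times\Sigma,\qquad S_+=\{\infty\}\times\Sigma .
\]
Define
\[
M_q=U_-\cup_{\Phi_q}U_+
\]
by identifying $x\in Z\subset U_-$ with $\Phi_q(x)\in Z\subset U_+$. By \eqref{eq:bounded} this is a closed manifold, and the $M_q$ form a smooth bundle over $Q$. We identify $Z$ with its copy in $U_+$, so that $M_q=S_-\sqcup Z\sqcup S_+$.

Choose a family of $\omega$-compatible almost complex structures $J_q$ on $Z$ with
\[
J_q=(\Phi_q)_*J_0\ \text{ on }\{s\le-1\},\qquad J_q=J_0\ \text{ on }\{s\ge1\}.
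\]
To be definite, interpolate between the two associated metrics using a function of $s$, and apply polar decomposition. Then $J_q$ extends over $M_q$. Near $S_\pm$ it equals $J_0$ in the chart $U_\pm$.

Let $\nu$ be an area form on $\CP^1$ that equals $ds\wedge d\theta$ for $|s|\le C_0+2$. Define $\omega_q$ to be $\nu+\sigma$ on $S_-\cup\{s\le-C_0-1\}$ in the chart $U_-$, to be $\nu+\sigma$ on $S_+\cup\{s\ge1\}$ in the chart $U_+$, and to be $\omega$ on the rest of $M_q$. The first two regions are disjoint by \eqref{eq:bounded}, and the pieces fit together because $\Phi_q$ is symplectic. Thus $\omega_q$ is a symplectic form compatible with $J_q$, and $S_\pm$ are $J_q$-holomorphic.

\begin{lem}\label{lem:ruled}
The manifold $(M_q,\omega_q)$ is an $S^2$-bundle with symplectic fibres over a surface of genus $g$. Its fibre class satisfies $A\cdot[S_\pm]=1$.
\end{lem}

\begin{proof}
We drop the subscript $q$ from $\Phi_q$ and $M_q$. The manifold $M$ is the homotopy pushout of $U_-\leftarrow Z\to U_+$. Since $\Phi$ is homotopic to the identity, $M$ is homotopy equivalent to $S^2\times\Sigma$, and both $S_\pm$ represent the class $[S]$ of $\{\mathrm{pt}\}\times\Sigma$. In particular the intersection form is even, so $M$ is minimal.

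Suppose first that the conclusion of Theorem~\ref{thm:liu} holds for $M$. Since $b_1(M)=2g$, it is then an $S^2$-bundle over a surface of genus $g$. The fibre class $A$ generates $\pi_2(M)$, so $A\cdot[S]=\pm1$. Theorem~\ref{thm:mcduff} and positivity of intersections show that the sign is positive. It remains to verify the hypothesis of Theorem~\ref{thm:liu}.

If $g\ge2$, then $M$ has signature zero, and $K^2=2\chi(M)=8-8g<0$.

Let $g=1$. The form $\kappa=w^{-1}dw\wedge dz$ trivializes the canonical bundle of $(Z,\omega)$. Homotopy classes of trivializations do not depend on the compatible almost complex structure, and they form a torsor over $H^1(Z;\Z)$. Since $\Phi$ acts trivially on $H^1(Z;\Z)$, it acts on this torsor by a translation. Let $m(\Phi)$ be the winding number of $\kappa$ relative to $\Phi_*\kappa$ along the $\theta$-circle. It follows that $m(\Phi^{-1})=-m(\Phi)$.

Relative to trivializations that extend over $S_\pm$, the section $\kappa$ has winding number $-1$ around a meridian of $S_+$, and $m(\Phi)-1$ around a meridian of $S_-$. Hence $K$ is Poincar\'e dual to $(m(\Phi)-2)[S]$. If $m(\Phi)\le0$, then $K\cdot[\omega_q]<0$, so $M$ is ruled. In that case the adjunction formula gives
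\[
-2=K\cdot A=m(\Phi)-2 .
\]
Thus $m(\Phi)\le0$ implies $m(\Phi)=0$. The same argument applies to $\Phi^{-1}$, and one of the two numbers $m(\Phi^{\pm1})$ is non-positive. So $m(\Phi)=0$ in all cases, and $K\cdot[\omega_q]<0$.
\end{proof}

\subsection{Parametrizing the leaves}

\begin{prop}\label{prop:leaves}
There are a family of diffeomorphisms $\chi_q$ of $Z$, and a family of diffeomorphisms of the form
\[
e_q(w,z)=(u_q(z)w,\ h_q(z)),\qquad u_q:\Sigma\to\C^*,\quad h_q\in\Diff(\Sigma),
\]
with the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item The form $\chi_q^*\omega$ is positive on the cylinders.
\item As $s\to+\infty$, the map $\chi_q$ converges to the identity in $C^1$.
\item As $s\to-\infty$, the map $e_q^{-1}\Phi_q^{-1}\chi_q$ converges to the identity in $C^1$.
\end{enumerate}
Convergence is measured in the product metric on $Z$, and is uniform in $q$.
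\end{prop}

\begin{proof}
By Lemma~\ref{lem:ruled} and Theorem~\ref{thm:mcduff}, the manifold $M_q$ is fibred by $J_q$-holomorphic spheres. By positivity of intersections, each of them meets each of $S_\pm$ once, transversely. For $z\in\Sigma$, consider the sphere through $(\infty,z)\in S_+$. Write $\zeta=1/w$ for the coordinate at infinity, both on $\CP^1$ and in $U_+$. The sphere has a unique holomorphic parametrization by $\CP^1$ that sends $0$ into $S_-$, sends $\infty$ to $(\infty,z)$, and has $\zeta$-component $\zeta+O(\zeta^2)$. Together these parametrizations define a diffeomorphism
\[
\CP^1\times\Sigma\longrightarrow M_q
\]
that depends smoothly on $q$ and takes $S_\pm$ to $S_\pm$. Let $\chi_q$ be its restriction to $Z$. It is $J_q$-holomorphic on each cylinder, which proves (i).

Near $S_\pm$ the structure $J_q$ is the product complex structure. In the chart $U_+$, our diffeomorphism therefore has the form
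\[
(\zeta,z)\mapsto\big(\zeta\,u_+(\zeta,z),\ h_+(\zeta,z)\big),\qquad u_+(0,z)=1,\quad h_+(0,z)=z .
\]
In the chart $U_-$, where it is given by $\Phi_q^{-1}\chi_q$, it has the form
\[
(w,z)\mapsto\big(w\,u_-(w,z),\ h_-(w,z)\big).
\]
Here $u_\pm$ and $h_\pm$ are smooth in all variables and holomorphic in the first. Put $u_q=u_-(0,\cdot)$ and $h_q=h_-(0,\cdot)$. By transversality $u_q$ has no zeros, and $h_q$ is a diffeomorphism of $\Sigma$.

In the coordinate $s+i\theta$, multiplication by $u_\pm$ becomes a translation by a constant multiple of $\log u_\pm$. The vector fields $\partial_s$ and $\partial_\theta$ extend smoothly over $\CP^1\times\Sigma$ and vanish on $S_\pm$. Hence the maps in (ii) and (iii) differ from the identity by $O(e^{-2\pi|s|})$ in $C^1$.
\end{proof}

\section{Cut-offs}\label{sec:cutoff}

We keep the family $\Phi_q$ of Section~\ref{sec:compact}.

\subsection{Smooth cut-offs}
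\hfill\break
The markings are used through the following fact.

\begin{lem}\label{lem:EE}
Let $\Sigma'$ be a closed orientable surface of positive genus, or a Klein bottle. The group of diffeomorphisms of the universal cover of $\Sigma'$ that commute with $\pi_1(\Sigma')$ is weakly contractible.
\end{lem}

\begin{proof}
A diffeomorphism of $\Sigma'$ homotopic to the identity lies in the identity component $\Diff_0(\Sigma')$ \cite{Eps66}. So the group in question covers $\Diff_0(\Sigma')$, with deck group the centre of $\pi_1(\Sigma')$. By Earle and Eells \cite{EE69}, $\Diff_0(\Sigma')$ is contractible in genus at least two, and there the centre is trivial. For the torus and the Klein bottle it is homotopy equivalent to its subgroup of translations, $T^2$ or $S^1$. The preimage of this subgroup is $\R^2$ or $\R$.
\end{proof}

\begin{prop}\label{prop:smooth}
There are a family of diffeomorphisms $\psi_q$ of $Z$ and a constant $C$ such that $\psi_q=\Phi_q$ on $\{s\le-C\}$, $\psi_q=\id$ on $\{s\ge C\}$, and $\psi_q^*\omega$ is positive on the cylinders.
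\end{prop}

\begin{proof}
We omit $q$. Since $Q$ is compact, all constants and auxiliary functions of $s$ can be chosen independently of it.

\emph{Step 1: straightening the ends.} Let $L$ be large. On $\{s\ge L\}$ the map $\chi$ of Proposition~\ref{prop:leaves} is $C^1$-close to the identity, so $\chi(x)=\exp_x\xi(x)$ for a $C^1$-small vector field $\xi$. Multiply $\xi$ by a function $\beta(s-L)$, where $\beta$ is fixed, equals $1$ near $0$, and vanishes on $[1,\infty)$. Treat $e^{-1}\Phi^{-1}\chi$ on $\{s\le-L\}$ in the same way. We obtain a map $\chi':Z\to Z$ with
\[
\chi'=\Phi e\ \text{ on }\{s\le-L-1\},\qquad
\chi'=\chi\ \text{ on }\{|s|\le L\},\qquad
\chi'=\id\ \text{ on }\{s\ge L+1\}.
\]
For large $L$ it is a proper local diffeomorphism. It is homotopic to $\chi$, so it is a diffeomorphism.

The forms $\omega$ and $(\Phi e)^*\omega=e^*\omega$ are invariant under translation in $(s,\theta)$, and both restrict to $ds\wedge d\theta$ on the cylinders. Their pull-backs by maps sufficiently $C^1$-close to the identity are still positive on the cylinders. So $(\chi')^*\omega$ is positive on the cylinders when $L$ is large.

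\emph{Step 2: removing $e$.} Consider the lift of $\chi'$ to the universal cover that is the identity over $\{s\ge L+1\}$. It is a marking. Together with the marking of $\Phi$, it determines a marking of $e$ that depends continuously on $q$. This marking has the form
\[
(s,\theta,\tilde z)\mapsto\big(s+a(z),\ \theta+b(z),\ \tilde h(\tilde z)\big).
\]
Because it commutes with $\pi_1(\Sigma)$, both $a$ and $b$ are real-valued functions on $\Sigma$, and $\tilde h$ commutes with $\pi_1(\Sigma)$. By Lemma~\ref{lem:EE} there is a homotopy of families $h^r$, $r\in[0,1]$, in $\Diff(\Sigma)$ with $h^0=\id$ and $h^1=h$.

Choose $r:\R\to[0,1]$ with $r(s)=1$ for $s\ge-L-2$, with $r(s)=0$ for $s\ll0$, and with $|r'|$ small. Define
\[
e'(s,\theta,z)=\big(s+r(s)a(z),\ \theta+r(s)b(z),\ h^{r(s)}(z)\big).
\]
To see that $e'$ is a diffeomorphism, use $(s,\theta,z')$ as coordinates on the source, where $z'=h^{r(s)}(z)$. In these coordinates $e'$ preserves $z'$, it translates $\theta$, and its first component has $s$-derivative $1+O(|r'|)$. The last component of $e'$ does not depend on $\theta$, so $(e')^*\omega$ restricts to
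\[
\big(1+r'(s)a(z)\big)\,ds\wedge d\theta
\]
on the cylinders. This is positive.

Put $\psi=\chi'e^{-1}e'$. The diffeomorphism $e^{-1}e'$ is the identity on $\{s\ge-L-2\}$, and so it preserves the complement of that set. Hence $\psi=\chi'$ for $s\ge-L-2$ and $\psi=\Phi e'$ for $s\le-L-2$. It has the required properties.
\end{proof}

\subsection{Symplectic cut-offs}
\hfill\break
This subsection is needed for Theorem~\ref{thm:families}, but not for the results on spaces of forms. Let $\pi_*$ denote integration of compactly supported forms along the fibres of $Z\to N$. It induces an isomorphism $H^2_c(Z;\R)\cong H^1(N;\R)$. For $\psi_q$ as in Proposition~\ref{prop:smooth}, put
\[
c(\psi_q)=[\pi_*(\psi_q^*\omega-\omega)]\in H^1(N;\R).
\]
Let $\alpha_q$ be the harmonic representative of this class, pulled back to $Z$. Let $R^t_q$ be the symplectic flow of the vector field $\xi$ defined by $\omega(\xi,\cdot)=\alpha_q$. The form $\alpha_q$ is the sum of a multiple $c_0\,d\theta$ and a harmonic form on $\Sigma$. So $R^t_q$ is the product of the translation $s\mapsto s+c_0t$ with a flow on $\Sigma$, which is a translation if $g=1$. In particular $R_q^t$ commutes with $T^\tau$.

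\begin{prop}\label{prop:symplectic}
There are a family of symplectomorphisms $\Psi_q$ of $Z$ and a constant $C'$ such that $\Psi_q=\Phi_qR^1_q$ on $\{s\le-C'\}$ and $\Psi_q=\id$ on $\{s\ge C'\}$.
\end{prop}

\begin{proof}
We again omit $q$.

\emph{Step 1: correcting the class.} Choose $r:\R\to[0,1]$ with $r(s)=0$ for $s\ge-C$, with $r(s)=1$ for $s\ll0$, and with $|c_0r'|<1$. The map $R'(x)=R^{r(s(x))}(x)$ is a diffeomorphism. Since $R^t$ preserves $\omega$ and $\alpha$, we have $(R')^*\omega=\omega+dr\wedge\alpha$. The map $\psi$ is symplectic on the support of $R'$, so
\[
\Omega:=(\psi R')^*\omega=\psi^*\omega+dr\wedge\alpha .
\]
This form is positive on the cylinders, and $\Omega-\omega$ has compact support. Since $\pi_*(dr\wedge\alpha)=-\alpha$, there is a unique function $\ell$ on $N$ of mean zero with $\pi_*(\Omega-\omega)=d\ell$.

Write $\Omega-\omega=ds\wedge\mu_s+\eta_s$, where $\mu_s$ and $\eta_s$ are forms on $N$. Let $\varrho(s)$ equal $0$ for $s\ll0$ and $1$ for $s\gg0$. Then
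\[
\lambda=\int_{-\infty}^s\mu_{s'}\,ds'-d(\varrho\,\ell)
\]
has compact support, depends smoothly on $q$, and satisfies $\Omega=\omega+d\lambda$.

\emph{Step 2: correcting the form.} We use Thurston's construction \cite{Thu76}, followed by a rescaling that plays the part of inflation in \cite{LM96}. For $\Lambda\ge0$ and $t\in[0,1]$, the form $\omega+t\,d\lambda+\Lambda\sigma$ has square
\[
(\omega+t\,d\lambda)^2+2\Lambda\,(\omega+t\,d\lambda)\wedge\sigma .
\]
The last wedge product is positive, because $\omega$ and $\Omega$ are both positive on the cylinders. So the form is symplectic when $t=1$, for every $\Lambda\ge0$. It is also symplectic for every $t$ when $\Lambda$ equals a sufficiently large constant $\Lambda_0$.

Let $D_\Lambda(s,\theta,z)=((1+\Lambda)s,\theta,z)$. Then
\[
\frac1{1+\Lambda}D_\Lambda^*(\omega+t\,d\lambda+\Lambda\sigma)
=\omega+d\Big(\frac t{1+\Lambda}D_\Lambda^*\lambda\Big).
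\]
Let $(\Lambda,t)$ move along segments from $(0,1)$ to $(\Lambda_0,1)$, and then to $(\Lambda_0,0)$. We obtain a path of symplectic forms from $\Omega$ to $\omega$. Each differs from $\omega$ by the differential of a given $1$-form, and these $1$-forms have support in a common compact set. Moser's argument gives a family $G$ in $\Diff_c(Z)$ with $G^*\Omega=\omega$. Put $\Psi=\psi R'G$.
\end{proof}

\section{Finite Covers and Spaces of Forms}\label{sec:covers}

\subsection{Symplectomorphisms of finite covers}

\begin{prop}\label{prop:moving}
Let $\Phi_p$, $p\in P$, be the unwrapping of a marked family of symplectomorphisms of a model.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item The family $\Phi$ has a moving cut-off.
\item The family $\Phi$ is homotopic, through symplectomorphisms commuting with $T$, to a family that has a moving cut-off consisting of symplectomorphisms.
\end{enumerate}
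\end{prop}

\begin{proof}
Put $\Phi_{p,\tau}=T^{-\tau}\Phi_pT^\tau$, and mark it by lifting the flow $T^\tau$ to the universal cover. The lift of $T^1$ is a deck transformation over $X$, so it commutes with the marking of $\Phi_p$. Thus $\Phi_{p,\tau}$ is a marked family parametrized by $Q=P\times\R/\Z$. It satisfies \eqref{eq:bounded} because it commutes with $T$. Let $\psi_{p,\tau}$ be given by Proposition~\ref{prop:smooth}. Then
\[
\psi_p^\tau=T^\tau\psi_{p,\tau}T^{-\tau},\qquad\tau\in\R,
\]
is a moving cut-off of $\Phi_p$. This proves (i).

As $\tau$ ranges over a bounded interval, $\psi^\tau_p$ is an isotopy that is stationary outside a compact set. So the class of $(\psi_p^\tau)^*\omega-\omega$ in $H^2_c(Z;\R)$ is constant. The map $T^\tau$ preserves $\omega$ and acts trivially on $H^2_c(Z;\R)$. Hence $c(\psi_{p,\tau})$ does not depend on $\tau$, and neither does the flow $R^t_{p,\tau}$, which we denote by $R^t_p$. Let $\Psi_{p,\tau}$ be given by Proposition~\ref{prop:symplectic}. Since $R^t_p$ commutes with $T^\tau$, the symplectomorphisms $T^\tau\Psi_{p,\tau}T^{-\tau}$ form a moving cut-off of $\Phi_pR^1_p$. The homotopy in (ii) is $\Phi_pR_p^t$.
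\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:families} and~\ref{thm:virtual}]
Theorem~\ref{thm:families} follows from Proposition~\ref{prop:moving}(ii) and Lemma~\ref{lem:windows}. For Theorem~\ref{thm:virtual} we may assume that $X$ is a model, by Lemma~\ref{lem:rational}. Choose a marking of $\phi$. The isotopy given by Theorem~\ref{thm:families} descends to $Z/\langle T^n\rangle$.
\end{proof}

\subsection{Injectivity}

\begin{proof}[Proof of Theorem~\ref{thm:injective}]
Let $F_p$ be a family in $\mathcal D(N)$. Suppose there is a homotopy $\omega_{p,t}$ in $\mathcal S(X,\omega)$ with $\omega_{p,0}=F_p^*\omega$ and $\omega_{p,1}=\omega$. We may take it to be smooth. We show that $F$ is homotopic to $\id$.

If $X=T^4$ and $\eta$ is a sufficiently small constant $2$-form, then the forms
\[
\omega_{p,t}+(1-t)F_p^*\eta+t\eta
\]
are symplectic. They give a homotopy of the same kind with $\omega+\eta$ in place of $\omega$. We may therefore assume that $\omega$ is rational. By Lemma~\ref{lem:rational}, we may assume in all cases that $X$ is a model.

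Each $F_p$ has a unique marking that is the identity over $\{s=0\}$, obtained by lifting a compactly supported homotopy from the identity. By uniqueness these markings vary continuously. The unwrapping of $F$ is the periodic extension $\widehat F$.

Moser's argument, with primitives chosen by Hodge theory, gives diffeomorphisms $G_{p,t}$ of $X$ with $G_{p,0}=\id$ and $G_{p,t}^*\omega_{p,t}=F_p^*\omega$. Then $F_pG_{p,t}^{-1}$ is a homotopy from $F$ to a family $\phi$ of symplectomorphisms. Extend the marking along this homotopy and unwrap. We find that $\widehat F$ is homotopic to the unwrapping of $\phi$, through diffeomorphisms commuting with $T$.

By Proposition~\ref{prop:moving}(i) and Lemma~\ref{lem:windows}, for every large $n$ the family $\widehat F$ is homotopic to $\id$ through diffeomorphisms commuting with $T^n$. By Lemma~\ref{lem:unwrap}, $F$ is homotopic to $\id$ in $\Diff_c((0,1)\times N)$. This homotopy stays in $\mathcal D(N)$, which is a union of path components.

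For $k\ge1$, taking the parameter space to be $S^k$ shows that the induced homomorphism has trivial kernel. For $k=0$, if $F^*\omega$ and $(F')^*\omega$ are isotopic, we apply the argument to the single map $F(F')^{-1}$.
\end{proof}

\section{Real Structures}\label{sec:real}

Let $X=T^4$ be the model with $v=0$ and $\sigma=dx\wedge dy$. The formula
\[
\iota(s,\theta,z)=(s,-\theta,\rho(z)),\qquad\rho(x,y)=(x+\tfrac12,-y),
\]
defines free orientation-preserving involutions of $X$ and of $Z$, and a lift $\tilde\iota$ to $\R^4$. They commute with $T^\tau$, are isometries, and reverse the signs of $\omega$ and $J_0$.

\begin{prop}\label{prop:real}
Let $F\in\mathcal D(T^3)$ commute with $\iota$. Suppose that $F^*\omega$ is isotopic to $\omega$ through real forms. Then the diffeomorphism induced by $F$ is isotopic to the identity in $\Diff_c((0,1)\times T^3/\iota)$.
\end{prop}

\begin{proof}
We follow the proof of Theorem~\ref{thm:injective}, and check that each step commutes with $\iota$.

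The primitives in Moser's argument, chosen by Hodge theory for the flat metric, change sign under $\iota$. So the vector fields are invariant, and $F$ is isotopic to a symplectomorphism $\phi$ through maps commuting with $\iota$. The marking of $F$ commutes with $\tilde\iota$, since their commutator is a deck transformation with fixed points. By continuity the same holds for $\phi$, and hence for the family $\Phi_\tau=T^{-\tau}\Phi T^\tau$ formed from its unwrapping.

Now apply Sections~\ref{sec:compact} and~\ref{sec:cutoff} to this family.
\begin{itemize}[leftmargin=*]
\item The interpolated metric is $\iota$-invariant, so $\iota_*J_\tau=-J_\tau$. Thus $\iota$ extends to an anti-holomorphic involution of $M_\tau$ preserving $S_\pm$. It permutes the holomorphic spheres meeting $S_+$ once. On the coordinate $w$ it acts by complex conjugation, which respects the normalization in Proposition~\ref{prop:leaves}. By uniqueness, $\chi_\tau$ commutes with $\iota$, and so does $e_\tau$.
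\item Step~1 of Proposition~\ref{prop:smooth} uses only the metric and functions of $s$.
\item In Step~2 the marking of $e_\tau$ commutes with $\tilde\iota$. Hence $a\circ\rho=a$ and $b\circ\rho=-b$, and $\tilde h$ commutes with the fundamental group of the Klein bottle $T^2/\rho$. By Lemma~\ref{lem:EE} we may choose the homotopy $h^r$ to commute with $\rho$. Then $e'$ commutes with $\iota$.
\end{itemize}
The moving cut-off of Proposition~\ref{prop:moving}(i) therefore descends to $Z/\iota=\R\times T^3/\iota$. We conclude by applying Lemmas~\ref{lem:windows} and~\ref{lem:unwrap} to this cylinder.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Balls and solid tori}
\hfill\break
Write $N=S^1\times\Sigma$. Let $B^3\subset(0,1)\times\Sigma$ and $B^4\subset(0,1)\times N$ be interiors of embedded closed balls. Every compactly supported diffeomorphism of $S^1\times B^3$ or of $B^4$ is homotopic to the identity with compact support, by a straight-line homotopy in the universal cover. So these groups lie in $\mathcal D(N)$.

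\begin{lem}\label{lem:embed}
The inclusions of $\Diff_c(S^1\times B^3)$ and of $\Diff_c(B^4)$ into $\mathcal D(N)$ are injective on $\pi_k$ for all $k\ge0$.
\end{lem}

\begin{proof}
Embed $(0,1)\times\Sigma$ in $\R^3$. A null-homotopy in $\mathcal D(N)$ of a family $F$ in $\Diff_c(S^1\times B^3)$ extends by the identity to $S^1\times\R^3$. By the disc theorem there is a diffeomorphism $\R^3\to B^3$ that is the identity on the projection of the support of $F$. Conjugating by it gives a null-homotopy of $F$ in $\Diff_c(S^1\times B^3)$. The argument for $B^4$ is the same, using an embedding of $S^1\times\R^3$ in $\R^4$.
\end{proof}

\subsection{Infinitely many components}

\begin{thm}[Budney-Gabai \cite{BG19}; see also Watanabe \cite{Wat20}]\label{thm:BG}
The group $\pi_0\Diff_c(S^1\times B^3)$ is not finitely generated.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
By Lemma~\ref{lem:embed} and Theorem~\ref{thm:injective}, this infinite group injects into $\pi_0\,\mathcal S(X,\omega)$.
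\end{proof}

\begin{rem}
Infinitely many of these components contain forms homotopic to $\omega$ through non-degenerate $2$-forms. Indeed, the derivative defines a homomorphism from $\pi_0\Diff_c(S^1\times B^3)$ to the finitely generated abelian group $\pi_3SO(4)\oplus\pi_4SO(4)$. Its kernel is infinite by Theorem~\ref{thm:BG}. For $F$ in the kernel, homotopies of $dF$ and of $F$ to the identity carry $F^*\omega$ to $\omega$.
\end{rem}

\begin{rem}
Watanabe \cite{Wat18} proved that $\pi_1\Diff_c(B^4)\otimes\mathbb Q\ne0$. By Lemma~\ref{lem:embed} and Theorem~\ref{thm:injective}, the component of $\omega$ itself has infinite fundamental group.
\end{rem}

\subsection{The diffeomorphism detected by real monopoles}

\begin{thm}[Kang-Park-Taniguchi \cite{KPT26}]\label{thm:KPT}
There is an orientation-preserving smooth involution of $S^4$ that is not smoothly isotopic to the identity.
\end{thm}

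Their involution is the deck transformation of the double branched cover along a Cappell-Shaneson $2$-knot, whose real Seiberg-Witten degree has absolute value $3$. Extension by the identity is an isomorphism $\pi_0\Diff_c(B^4)\to\pi_0\Diff^+(S^4)$, so the theorem gives a class $[f]\in\pi_0\Diff_c(B^4)$ of order two. Any two orientation-preserving embeddings of a closed ball in a connected $4$-manifold are isotopic. Hence the product of two copies of $f$, supported in disjoint balls, is isotopic to the identity.

\begin{proof}[Proof of Theorem~\ref{thm:real}]
For (i), place $f$ in a ball contained in both $B$ and $(0,1)\times N$. By Lemma~\ref{lem:embed} and Theorem~\ref{thm:injective}, the form $f^*\omega$ is not isotopic to $\omega$. On a connected double cover, $f$ lifts to a product of two copies of itself, which is isotopic to the identity. So the pulled-back forms are isotopic.

For (ii), place $f$ in a ball $B^4\subset(0,1)\times T^3$ whose closure is disjoint from its image under $\iota$. Put $F=f\circ(\iota f\iota)$. This commutes with $\iota$, so $F^*\omega$ is real. Since $\iota$ preserves orientation, $F$ is a product of two copies of $f$. Thus $F^*\omega$ is isotopic to $\omega$.

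Suppose the two forms were isotopic through real forms. By Proposition~\ref{prop:real}, a single copy of $f$ would be trivial in $\pi_0\Diff_c((0,1)\times T^3/\iota)$. Now $T^3/\iota$ is the unit circle bundle of $\underline\R\oplus\mathfrak o$ over the Klein bottle, where $\mathfrak o$ is the orientation line bundle. This plane bundle is the normal bundle of a Klein bottle embedded in $\R^4$ with normal Euler number zero. Hence $(0,1)\times T^3/\iota$ embeds in $\R^4$. As in Lemma~\ref{lem:embed}, it would follow that $[f]$ is trivial in $\pi_0\Diff_c(B^4)$, contradicting Theorem~\ref{thm:KPT}.
\end{proof}

\end{document}
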